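# Quasi-isometric rigidity of handlebody groups and Torelli groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that in genus at least three every self-quasi-isometry of the handlebody group is at bounded distance from conjugation by a homeomorphism of the handlebody. Consequently, any group quasi-isometric to the handlebody group is virtually isomorphic to it. We prove the corresponding theorems for the Torelli group, the Johnson kernel and, in genus at least seven, every term of the Johnson filtration.

## 1. Introduction

Let $V$ be a handlebody of genus $g\ge3$, let $S=\partial V$, and put $k=g-1$. Let $\mathrm{Mod}<\mathrm{Mod}^\pm$ be the mapping class group of $S$ and its extended version. Let $\mathcal H<\mathcal H^\pm$ be the subgroups of classes that extend over $V$. Let $\mathcal I$ be the Torelli group and $\mathcal K$ the Johnson kernel.

### Previous results

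Korkmaz and Schleimer [KS] proved that $\mathcal H^\pm$ is the automorphism group of the disk complex, and asked for its abstract commensurator. Hensel [He] showed that this is again $\mathcal H^\pm$. Hensel and Horbez [HeHo] proved measure equivalence rigidity, and deduced rigidity for automorphisms of Cayley graphs. Quasi-isometric rigidity remained open. It is raised in [HeHo] and posed as a problem in [AHHW, §2.3].

The commensurators of $\mathcal I$, $\mathcal K$ and many other normal subgroups are known [FI, BM1, Ki, BM2], as is measure equivalence rigidity of $\mathcal I$ [CK]. On the geometric side, Hagen and Sisto [HS] recently proved that $g-1$ is the largest $m$ for which $F_2^m$ coarsely embeds in $\mathcal I$ or $\mathcal K$. They conjectured the same value for quasi-isometric embeddings in $\mathcal H$.

The group $\mathrm{Mod}$ is quasi-isometrically rigid [BKMM, Ha, Bo]. Those proofs do not pass to $\mathcal H$ or $\mathcal I$, which are at least exponentially distorted [HH, BFP].

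### New results

Countable groups carry proper left-invariant metrics. A map $F$ is a *coarse equivalence with control $\eta$* if there is a map $\bar F$ in the opposite direction such that both maps send distances $\le t$ to distances $\le\eta(t)$, and both compositions are within $\eta(0)$ of the identity. Between finitely generated groups, coarse equivalences are exactly the quasi-isometries.

**Theorem A.** *Let $(G,N)$ be one of the following pairs.*

1. *$(\mathcal H,\mathcal H^\pm)$, with $g\ge3$.*
2. *$(\mathcal I,\mathrm{Mod}^\pm)$ or $(\mathcal K,\mathrm{Mod}^\pm)$, with $g\ge3$.*
3. *$(G,\mathrm{Mod}^\pm)$, with $g\ge7$, where $G\le\mathcal I$ is normal in $\mathrm{Mod}^\pm$ and every essential four-holed sphere supports a nonabelian free subgroup of $G$.*

*Then every coarse equivalence $F\colon G\to G$ is at bounded distance from $x\mapsto hxh^{-1}$ for a unique $h\in N$. The distance from $F(x)$ to $hx$ in $\mathrm{Mod}^\pm$ is bounded in terms of $G$ and the control of $F$.*

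The hypothesis on four-holed spheres holds whenever $\mathcal I/G$ is solvable. Indeed, a free group generated by two twists in a four-holed sphere acts on $H_1(S)$ through an abelian group, so it has solvable image in $\mathrm{Mod}/G$. Thus the hypothesis holds for $\mathcal K$, for every term of the Johnson filtration, and for every term of the lower central and derived series of $\mathcal I$.

**Corollary B.** *For $g\ge3$ we have $\mathrm{QI}(\mathcal H)\cong\mathcal H^\pm$ and $\mathrm{QI}(\mathcal I)\cong\mathrm{Mod}^\pm$. If a countable group $\Lambda$ is coarsely equivalent to a group $G$ as in Theorem A, then there is a homomorphism $\Lambda\to N$ with finite kernel and image commensurable with $G$.*

The main geometric step uses only the fact that $G$ preserves a Lagrangian subspace $L\subset H_1(S;\mathbb Q)$. For $\mathcal H$, take the kernel of the map to $H_1(V;\mathbb Q)$. Let $\mathcal L<\mathrm{Mod}$ be the stabilizer of $L$, with the metric restricted from $\mathrm{Mod}$.

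Throughout, *torus* means one-holed torus. A *decomposition* is a multicurve $\sigma$ such that each complementary component, or *piece*, is a torus or has $\chi=-2$, and each curve has different pieces on its two sides. The product region $P(\sigma)$, defined in §2, is at finite Hausdorff distance from the stabilizer of $\sigma$.

**Theorem C.** *Let $\Gamma=\Gamma_1\times\dots\times\Gamma_m$, where the $\Gamma_i$ are finitely generated nonamenable groups. Let $f\colon\Gamma\to\mathcal L$ be $K$-Lipschitz, with fibres of size at most $K$. Then $m\le k$.*

*If $m=k$, there is a unique decomposition $\sigma$ such that $f(\Gamma)$ lies in a bounded neighbourhood of $P(\sigma)$. The radius of this neighbourhood depends only on $K$, $L$ and the groups $\Gamma_i$ with their generating sets. Moreover, $f(\Gamma)$ has unbounded projection to the curve graph of every torus piece of $\sigma$.*

The first assertion proves the conjecture of Hagen and Sisto. For the matching lower bound, take $g-1$ disjoint four-holed spheres bounded by meridians. They support a subgroup $F_2^{g-1}<\mathcal H$ that is undistorted in $\mathrm{Mod}$, hence in $\mathcal H$.

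### Method

Random flats in $\Gamma$ are undistorted by $f$, even after Dehn twists are made cheap. The underlying counting idea appears in [HuS], and [HS] uses it to discard twist directions. We differentiate these flats in an asymptotic cone. The Lagrangian forces tori to move in pairs, so $k$ independent directions use up the whole surface, and any $k-1$ of them determine the decomposition. An argument with closed differential forms then shows that the decomposition is constant along the flat. Theorem A follows by reduction to automorphisms of complexes, in the case of $\mathcal H$ to [KS].

## 2. Coordinates on asymptotic cones

### Background

A *domain* is a connected essential subsurface other than a pair of pants. We allow $S$ and annuli; for an annulus $W$, $\partial W$ means its core. A multicurve *cuts* $W$ if it has nonempty projection to the curve graph $\mathcal C(W)$. Distinct domains are disjoint unless the boundary of one cuts the other.

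Let $M(W)$ be the marking graph of $W$, and let $d$ be the metric on $M=M(S)$. Write $d_W$ for distance after projection to $\mathcal C(W)$. Fix $\mu_0\in M$, and write $x$ for $x\mu_0$ when $x\in\mathrm{Mod}^\pm$. Let $P(\sigma)$ be the set of markings whose base contains $\sigma$. We use the following standard facts [MM; BKMM, §§2–3], which also hold in each nonannular domain.

**(M1)** The projections $M\to M(W)$ are uniformly coarsely Lipschitz and coarsely compatible with nesting. They identify $P(\sigma)$ quasi-isometrically with the product of the $M(W)$ over the complementary domains and the annuli of $\sigma$. The stabilizer of $\sigma$ acts cocompactly on $P(\sigma)$. If $\sigma\cup\tau$ is a multicurve, then
$$d(\mu,P(\sigma\cup\tau))\le C\big(d(\mu,P(\sigma))+d(\mu,P(\tau))+1\big).$$

**(M2)** The metric $d$ is comparable to the sum of those $d_W$ that exceed a fixed threshold. If $\sigma$ cuts $W$, then $P(\sigma)$ has uniformly bounded projection to $\mathcal C(W)$.

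**(M3)** Any two markings $\mu,\nu$ are joined by a hierarchy path. This is a uniform quasigeodesic that projects to a uniform unparametrized quasigeodesic in each $\mathcal C(W)$. It meets $P(\partial W)$ if $d_W(\mu,\nu)$ is large. It is a concatenation of at most $C(d_S(\mu,\nu)+1)$ subpaths, each of which is a single edge or lies in $P(c)$ for some curve $c$.

For a nonannular domain $Y$, define a smaller path metric $\rho_Y$ on $M(Y)$ as follows. For each base curve $c$ of a marking $\mu$ and each $m\ne0$, add an edge of length $1+\log|m|$ from $\mu$ to $T_c^m\mu$. Write $\rho=\rho_S$, and put $\rho_Y=0$ if $Y$ is a pair of pants.

For large $s$, the sum of $e^{-s\cdot\mathrm{length}}$ over the edges at any vertex is at most $1/2$. Summing over paths gives
$$\#\{\nu:\rho(\mu,\nu)\le R\}\le2e^{sR}.\tag{1}$$

### Tree coordinates

Fix a nonprincipal ultrafilter $\omega$ and scales $s_n\to\infty$. Let $M_\omega$ be the asymptotic cone based at $\mu_0$, and let $\mathcal L_\omega\subset M_\omega$ be the limit of $\mathcal L$.

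When working in the cone, domains and multicurves are sequences of such objects, up to $\omega$-almost sure equality. We obtain closed sets $P_\omega(\sigma)$ and limit pseudometrics $\rho_Y$ on $M_\omega$. By (M1), $P_\omega(\sigma\cup\tau)=P_\omega(\sigma)\cap P_\omega(\tau)$ whenever $\sigma\cup\tau$ is a multicurve.

For nonannular $W$, the cone of $M(W)$ is tree-graded, and every limit of regions $P(c)\subset M(W)$ lies in one piece of the tree-grading. In complexity one, these limits of twist lines are the pieces. Collapsing the pieces gives an $\mathbb R$-tree. For an annulus, take the tree to be the cone of $\mathcal C(W)$. Let $\delta_W$ be the pseudometric on $M_\omega$ pulled back from this tree.

**Theorem** (Behrstock–Druţu–Sapir [BDS, Theorem 1.1]). *The sum $\sum_W\delta_W$ is bi-Lipschitz to $d$. Limits of hierarchy paths are geodesics for this sum, and so project monotonically to geodesics in each tree. The same holds with $S$ replaced by a nonannular domain.*

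For a torus $U$, put $\theta_U=\lim_\omega d_{U_n}/s_n$. For every other nonannular domain, put $\theta_W=\delta_W$. Annuli have no $\theta$-coordinate. Each $\theta_W$ is pulled back from an $\mathbb R$-tree. By (M2), (M3) and the theorem, $\sum\theta_W\le Cd$, and limit hierarchy paths are monotone for every $\theta_W$.

**Lemma 2.1.** *Let $\kappa_W$ be $\delta_W$ or $\theta_W$. If $\sigma$ cuts $W$, then $\kappa_W$ vanishes on $P_\omega(\sigma)$. Every point outside $P_\omega(\partial W)$ has a neighbourhood on which $\kappa_W$ vanishes.*

*Proof.* If $d_{W_n}(x_n,y_n)$ is $\omega$-bounded, then $\kappa_W(x,y)=0$. This is clear for annuli and for $\theta_U$. In the other cases, (M3) in $M(W)$ joins the two projections by a finite chain of pieces of the tree-grading.

The first assertion now follows from (M2). If $\kappa_W(x,y)>0$, then a hierarchy path from $x_n$ to $y_n$ meets $P(\partial W_n)$. Hence $d(x,P_\omega(\partial W))\le Cd(x,y)$, which gives the second assertion. ∎

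### Differentiation

Let $Q\subset\mathbb R^m$ be a closed cube and let $\varphi\colon Q\to M_\omega$ be Lipschitz. Let $\kappa\le Cd$ be a pseudometric. By Kirchheim's theorem [Kir], at almost every $p$ there is a seminorm $\kappa'_p$ with
$$\kappa(\varphi(p),\varphi(p+v))=\kappa'_p(v)+o(|v|).$$
A linear inequality between such pseudometrics that holds on $\varphi(E)$, for a measurable set $E$, holds for their differentials at almost every point of $E$. This follows from the Lebesgue density theorem.

If $\kappa$ is pulled back from a tree, then $\kappa'_p$ is $0$-hyperbolic. It is therefore the absolute value of a linear functional.

Consider either the family $(\delta_W)$ or the family $(\theta_W)$. Since its sum is at most $Cd$ and $Q$ is separable, only countably many members are nonzero on $\varphi(Q)$. Any subsum can be differentiated term by term almost everywhere. One inequality follows from finite partial sums, and the other from integration along lines and Lebesgue differentiation.

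Call $W$ *active at $p$*, for the given family, if its differential at $p$ is nonzero.

**Lemma 2.2.** *For almost every $p$, the active domains are pairwise disjoint, and $\varphi(p)\in P_\omega(\partial W)$ for each active $W$.*

*Proof.* The second assertion follows from Lemma 2.1. If $\partial W$ cuts $W'$, the same lemma shows that $W'$ is inactive almost everywhere on $\varphi^{-1}P_\omega(\partial W)$. There are only countably many pairs to consider. ∎

**Lemma 2.3.** *For every $\varepsilon>0$ there is $C_\varepsilon$ such that, for every nonannular domain $Y$,*
$$\rho_Y\le\varepsilon d+C_\varepsilon\sum_{W\subseteq Y}\theta_W\quad\text{on }M_\omega.$$

*Proof.* In a torus $U$, a hierarchy path consists of $O(d_U+1)$ single moves and powers of twists, and the total absolute exponent is $O(d+1)$. Since $\log m\le\varepsilon m+C_\varepsilon$, the lemma holds for tori. We treat $Y=S$; the remaining cases are identical.

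By (M1), we can travel within $P(\tau)$ by changing one factor at a time. An annular factor costs $O(\log(2+d))$ in the metric $\rho$, which vanishes in the cone. Torus factors are estimated as above. To the other factors $X$ we apply [BDS]. Thus, on $P_\omega(\tau)$,
$$\rho\le\varepsilon d+C_\varepsilon\sum_U\theta_U+C\sum_X\sum_{W\subseteq X}\delta_W,\tag{2}$$
where $U$ ranges over the torus components of $S\setminus\tau$ and $X$ over the others.

Let $\gamma$ be a limit hierarchy path from $x$ to $y$. At a generic time, let $\tau$ consist of the cores of the $\delta$-active annuli and the boundaries of the $\delta$-active tori. There are countably many possible $\tau$. By Lemma 2.2, $\gamma$ lies in $P_\omega(\tau)$ at that time.

No annulus or torus in the last sum of (2) is active. Differentiating therefore gives
$$\rho'\le\varepsilon d'+C_\varepsilon\sum_W\theta_W'$$
almost everywhere along $\gamma$. Now integrate, using monotonicity of the $\theta_W$ and the bound $\operatorname{length}(\gamma)\le Cd(x,y)$. ∎

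From now on, "active" refers to the family $(\theta_W)$. We write $\theta'_W=|\lambda_W|$, where $\lambda_W$ is a linear functional depending on $p$.

## 3. Flats in the Lagrangian stabilizer

### A torus cannot move alone

**Lemma 3.1.** *Let $U_1,\dots,U_t$ be disjoint tori, let $\tau$ be the union of their boundaries, and let $U_0$ be their complement. For each $i\ge1$ there is $j\in\{0,\dots,t\}\setminus\{i\}$ such that*
$$\theta_{U_i}\le C\rho_{U_j}\quad\text{on }\mathcal L_\omega\cap P_\omega(\tau).$$

*Proof.* Choose mapping classes $e_n$ carrying a fixed model configuration to $(U_{j,n})_j$. Let $\Lambda<\mathrm{Mod}$ be the group preserving each model subsurface. It preserves the corresponding orthogonal splitting
$$H_1(S;\mathbb Q)=H_0\oplus H_1\oplus\dots\oplus H_t.$$
Fix a norm on this space. Call a sequence of subspaces *small* if its terms are spanned by integer vectors of norm $e^{o(s_n)}$, along $\omega$. By Cramer's rule, smallness is preserved by intersection with a fixed rational subspace and by fixed rational linear maps.

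Represent $x\in\mathcal L_\omega\cap P_\omega(\tau)$ by elements $x_n\in e_n\Lambda$. Then $x_n=\ell_na_n$, where $\ell_n\in\mathcal L$ and $a_n$ has word length $o(s_n)$. Hence
$$L_x:=x_n^{-1}L=a_n^{-1}L$$
is small. If $y$ is another such point, then $h=y_n^{-1}x_n\in\Lambda$ is block diagonal and carries $L_x$ to $L_y$.

We have
$$d_{U_{i,n}}(x_n,y_n)\le C\log\|h|_{H_i}\|+C,\qquad\log\|h|_{H_j}\|\le C\rho_{U_{j,n}}(x_n,y_n)+C.\tag{3}$$
The first inequality is the logarithmic bound for Farey distance in terms of intersection number. For the second, assign norms on $H_j$ equivariantly to the markings of the model subsurface. Twists act unipotently, so an edge of $\rho_{U_j}$-length $l$ changes the norm by a factor of at most $e^{Cl}$.

For $J\ni i$, put $H_J=\bigoplus_{j\in J}H_j$, and let $r(J)$ be the dimension of the projection of $L_x\cap H_J$ to $H_i$. This number does not depend on $x$. Since $L_x$ is isotropic, $r(\{i\})\le1$. Also $r(\{0,\dots,t\})\ne0$, since otherwise $H_i\subset L_x^\perp=L_x$.

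Suppose first that $r(J)=1$ for some $J$. Then $h$ carries a small line in $H_i$ to a small line. The corresponding curves are within Farey distance $o(s_n)$ of a fixed curve. So $\theta_{U_i}(x,y)=0$ for all $x,y$, and any $j\neq i$ will do.

Otherwise there are $J$ and $j\in J\setminus\{i\}$ with $r(J)=2$ and $r(J\setminus\{j\})=0$. The projection of $L_x\cap H_J$ to $H_j\oplus H_i$ is then the graph of a surjection $A_x$ from a subspace of $H_j$ onto $H_i$. This graph is small. By Cramer's rule, $A_x$ and some right inverse $B_x$ have norm $e^{o(s_n)}$. Since
$$h|_{H_i}=A_y\circ h|_{H_j}\circ B_x,$$
the lemma follows from (3). ∎

**Lemma 3.2.** *Let $\varphi\colon Q\to\mathcal L_\omega$ be Lipschitz. At almost every $p$, the functionals $\lambda_W$ span a space of dimension at most $k$. If the dimension is $k$, then the complement of the active domains consists of annuli, and the active domains fall into $k$* blocks*. Each block is either one domain with $\chi=-2$, or two tori with proportional functionals. The functionals of the $k$ blocks are independent.*

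*Proof.* Suppose that the tori $U_1,\dots,U_t$ and $s$ other domains are active. They are disjoint, so $t+2s\le|\chi(S)|=2k$. Let $R$ be the span of the functionals of the $s$ other domains.

Combine Lemmas 3.1 and 2.3, differentiate, and let $\varepsilon\to0$. Only countably many configurations of tori occur, so this is legitimate almost everywhere. For each $i$ we find that either $\lambda_{U_i}\in R$ (the case $j=0$), or $\lambda_{U_i}$ is proportional to some other $\lambda_{U_j}$.

Thus every line outside $R$ that contains one torus functional contains at least two. The total dimension is at most $s+t/2\le k$. Equality throughout gives the stated description. ∎

### The decomposition is constant

**Proposition 3.3.** *Let $Q\subset\mathbb R^k$ be a closed cube and let $\varphi\colon Q\to\mathcal L_\omega$ be Lipschitz. Suppose that $\rho(\varphi(p),\varphi(q))\ge c|p-q|$ for some $c>0$ and all $p,q$. Then there is a unique decomposition $\sigma$ with $\varphi(Q)\subset P_\omega(\sigma)$. For each torus piece $U$ of $\sigma$, $\theta_U$ is not identically zero on $\varphi(Q)$.*

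*Proof.* Regard the $\theta_W$ as pseudometrics on $Q$. By Lemma 2.3, $\Theta=\sum\theta_W$ is bi-Lipschitz to the Euclidean metric. So the $\lambda_W$ span $(\mathbb R^k)^*$ almost everywhere, and Lemma 3.2 provides $k$ blocks at almost every $p$.

Let $\sigma(p)$ consist of the curves separating different blocks. It is a decomposition, because two tori cannot be adjacent when $g\ge3$. Every curve of $\sigma(p)$ borders two different blocks. Hence
$$\textit{any $k-1$ of the blocks at $p$ determine $\sigma(p)$.}\tag{4}$$

Only countably many values occur. Choose $\sigma$ such that $\Omega=\{p:\sigma(p)=\sigma\}$ has positive measure. We show that $\Omega$ has full measure.

All forms below have bounded measurable coefficients, and *closed* means closed as a distribution in the interior of $Q$. Wedge products of closed forms are closed, by mollification. Bounded pointwise limits of closed forms are also closed.

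A *$W$-function* is a function $u\colon Q\to\mathbb R$ that is Lipschitz for $\theta_W$. Its differential is almost everywhere a multiple of $\lambda_W$.

**Step 1.** *Let $U,U'$ be tori, let $B$ be the set where $\{U,U'\}$ is a block, and let $u$ be a $U$-function. Then $1_B\,du$ is closed.*

We may assume that $B$ has positive measure. Let $E$ be the compact set $\varphi^{-1}P_\omega(\partial U\cup\partial U')$. Apply Lemma 3.1 to the two tori $U,U'$.

The alternative $j=0$ is impossible for either torus, since on $B$ it would put $\lambda_U$ in the span of the functionals of the other blocks. So each torus controls the other. By Lemma 2.3:

- (a) for $p,q\in E$, we have $\theta_U(p,q)=0$ if and only if $\theta_{U'}(p,q)=0$;
- (b) $\ker\lambda_U=\ker\lambda_{U'}$ almost everywhere on $E$.

By (b), $1_B\,du=1_E\,du$ almost everywhere. Near any point outside $E$, one of $\theta_U,\theta_{U'}$ vanishes, by Lemma 2.1. Hence $\lambda_U\wedge\lambda_{U'}=0$ almost everywhere on all of $Q$.

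Put
$$D(p)=\min_{q\in E}(\theta_U+\theta_{U'})(p,q),\qquad\psi_n=\max(0,1-nD).$$
Almost everywhere, $d\psi_n$ lies in the span of $\lambda_U$ and $\lambda_{U'}$. So $d\psi_n\wedge du=0$, and $\psi_n\,du$ is closed. Letting $n\to\infty$ shows that $1_{\hat E}\,du$ is closed, where $\hat E=D^{-1}(0)$.

Property (a) passes from $E$ to $\hat E$. Near a point of $\hat E\setminus E$, one of the two pseudometrics vanishes, so both vanish on $\hat E$ near that point. Thus $u$ is locally constant on $\hat E\setminus E$, and $du=0$ almost everywhere there. This proves Step 1.

**Step 2.** *If $u_i$ is a $W_i$-function for $i=2,\dots,k$, then $1_\Omega\,du_2\wedge\dots\wedge du_k$ is closed.*

If $W_i$ is not a torus, then $du_i$ is closed and vanishes almost everywhere off the set where $\{W_i\}$ is a block. If $W_i$ is a torus, Step 1 writes $du_i$ as a countable sum of closed forms carried by disjoint sets, one for each possible block containing $W_i$.

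Expanding, we write $du_2\wedge\dots\wedge du_k$ as a countable sum of closed forms carried by disjoint sets. Two factors belonging to the same block are proportional. So each summand vanishes unless $k-1$ specified distinct blocks are present.

By (4), multiplication by $1_\Omega$ either leaves a summand unchanged or makes it zero. This proves Step 2.

**Step 3.** *The function $1_\Omega$ is almost everywhere constant.*

Step 2 says that
$$\int_\Omega d\zeta\wedge du_2\wedge\dots\wedge du_k=0\tag{5}$$
for every Lipschitz function $\zeta$ with compact support in the interior of $Q$.

Let $\mathcal A$ be the set of functions $u=\Psi(v_1,\dots,v_n)$, where $\Psi$ is smooth and each $v_l$ is a $W$-function for some $W$. By symmetry of the Hessian,
$$d\zeta\wedge du=\sum_l d\big(\zeta\,\partial_l\Psi(v_1,\dots,v_n)\big)\wedge dv_l.$$
Applying this in one slot at a time extends (5) to all $u_i\in\mathcal A$.

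Since $\Theta$ is bi-Lipschitz to the Euclidean metric, for large $C$ each coordinate function satisfies
$$p_a=\min_{q\in Q}\big(q_a+C\,\Theta(q,p)\big).$$
Restrict the minimum to a fine finite net. Truncate the sum $\Theta(q,\cdot)$, which converges uniformly by Dini's theorem. Finally, replace $\min_l z_l$ by $-n^{-1}\log\sum_l e^{-nz_l}$. This approximates $p_a$ uniformly by uniformly Lipschitz members of $\mathcal A$.

Jacobian minors of uniformly Lipschitz, uniformly convergent maps converge weak-$*$ in $L^\infty$. Hence (5) holds when the $u_i$ are coordinate functions. That is, $\int_\Omega\partial_a\zeta=0$ for all $a$ and all $\zeta$. This proves Step 3.

So $\Omega$ has full measure. By Lemma 2.2 and continuity, $\varphi(Q)\subset P_\omega(\sigma)$. The torus pieces of $\sigma$ are active on $\Omega$, which gives the last assertion.

For uniqueness, suppose that $\tau$ is a decomposition with $\varphi(Q)\subset P_\omega(\tau)$. By Lemma 2.1, $\tau$ cuts no active domain. So it consists of curves of $\sigma$ and curves having the same active domain on both sides. Omitting a curve of $\sigma$ would create a piece with $\chi\le-3$. Curves of the second kind are not allowed in a decomposition. Hence $\tau=\sigma$. ∎

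## 4. Proof of Theorem C

Give $\mathbb Z^m$ the sup norm. Call a $K$-Lipschitz map $\Phi\colon\mathbb Z^m\to\mathcal L$ *$(K,c,a)$-good* if
$$\rho(\Phi(p),\Phi(q))\ge c|p-q|\quad\text{whenever }|p-q|\ge a+\sqrt{|p|+|q|}.$$
Given a sequence of such maps with the same constants, translate them in $\mathcal L$ so that $\Phi_n(0)=1$. Then $\varphi(p)=\lim_\omega\Phi_n(\lfloor s_np\rfloor)$ is a Lipschitz map to $\mathcal L_\omega$ with $\rho(\varphi(p),\varphi(q))\ge c|p-q|$. In particular, by Lemmas 2.3 and 3.2, good maps exist only when $m\le k$.

**Lemma 4.1.** *There is $r=r(K,c,a)$ such that every $(K,c,a)$-good map $\Phi\colon\mathbb Z^k\to\mathcal L$ has a decomposition $\sigma=\sigma(\Phi)$ with*
$$d(\Phi(0),P(\sigma))\le r,\qquad d(\Phi(p),P(\sigma))=o(|p|).$$
*No other decomposition satisfies the second estimate on the positive orthant, or on the negative orthant. The map $\Phi$ has unbounded projection to $\mathcal C(U)$ for each torus piece $U$.*

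*Proof.* We have the following two statements, with constants depending only on $K,c,a$.

- There are $\varepsilon>0$ and $R_1$ such that, for $R\ge R_1$, at most one decomposition $\sigma$ has $\Phi([0,R]^k)$ within $\varepsilon R$ of $P(\sigma)$.
- For each $\varepsilon'>0$ there is $R_2(\varepsilon')$ such that, for $R\ge R_2(\varepsilon')$, some decomposition $\sigma_R$ has $\Phi([-R,R]^k)$ within $\varepsilon'R$ of $P(\sigma_R)$.

Indeed, a sequence of counterexamples, rescaled by $s_n=R_n\to\infty$, would contradict respectively the uniqueness or the existence in Proposition 3.3.

Take $\varepsilon'=\varepsilon/2$ and $R_0=\max(R_1,R_2(\varepsilon'))$. The first statement gives $\sigma_R=\sigma_{R'}$ whenever $R_0\le R\le R'\le2R$. So $\sigma=\sigma_R$ is independent of $R\ge R_0$, and we may take $r=\varepsilon R_0$.

Smaller values of $\varepsilon'$ give the same $\sigma$, which proves the sublinear estimate. The remaining assertions follow by applying Proposition 3.3 to the rescalings of $\Phi$. ∎

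Now let $f$ be as in Theorem C, and fix $\gamma=(\gamma_i)\in\Gamma$. Let $(w^i_n)_{n\in\mathbb Z}$ be independent two-sided simple random walks on the $\Gamma_i$, with $w^i_0=\gamma_i$. Put
$$\Phi(p)=f(w^1_{p_1},\dots,w^m_{p_m}).$$
This map is $mK$-Lipschitz. By Kesten's theorem [Ke], there is $\beta<1$ such that every $n$-step transition probability of each walk is at most $\beta^n$.

Given $p,q$, choose $i$ with $|p_i-q_i|=|p-q|$, and assume by symmetry that $|q_i|\ge|p_i|$. Condition on the other walks and on $w^i_{p_i}$. This determines $\Phi(p)$, while $w^i_{q_i}$ still involves at least $|p-q|/2$ independent steps. By (1) and the bound on fibres,
$$\Pr\big[\rho(\Phi(p),\Phi(q))\le c|p-q|\big]\le CK\,e^{sc|p-q|}\beta^{|p-q|/2}.$$

Choose $c>0$ with $e^{sc}\beta^{1/2}<1$. The sum of these bounds over the pairs in the definition of goodness tends to $0$ as $a\to\infty$. So $\Phi$ is almost surely good for some $a$. Moreover, it is $(mK,c,a_0)$-good with positive probability, where $a_0$ depends only on the stated data. In particular, $m\le k$.

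Suppose that $m=k$. By Lemma 4.1, $\sigma(\Phi)$ is determined by the forward halves of the walks. It is also determined by the backward halves. These are independent, so $\sigma(\Phi)$ is almost surely equal to a constant $\sigma_\gamma$.

Condition on the first forward step of one walk, and shift the positive orthant by that step. The Markov property and uniqueness in Lemma 4.1 show that $\sigma_\gamma=\sigma_{\gamma'}$ for every neighbour $\gamma'$ of $\gamma$. Hence $\sigma=\sigma_\gamma$ is independent of $\gamma$.

Since $\Phi(0)=f(\gamma)$, we get $d(f(\gamma),P(\sigma))\le r(kK,c,a_0)$ for every $\gamma$. Uniqueness and the assertion about tori follow from Lemma 4.1. ∎

## 5. Coarse equivalences permute decompositions

Let $G$ and $F$ be as in Theorem A. Let $\mathcal D$ be the set of decompositions without torus pieces. When $G=\mathcal H$, we also require all their curves to be meridians. Curves of members of $\mathcal D$ are nonseparating, since each side of a separating curve has odd Euler characteristic.

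Suppose that $v\mapsto v'$ is a map from a $G$-invariant set of multicurves to multicurves. We say that $F$ *respects* this map if for each $r$ there is $r'$, depending only on $r$, $G$ and the control of $F$, such that
$$d(x,P(v))\le r\ \Longrightarrow\ d(F(x),P(v'))\le r'\qquad(x\in G).$$
We use the same term for subsurfaces, via their boundaries. We will often use the fact that $d(x,P(v))\le r$ confines $x^{-1}v$ to a finite set depending only on $r$.

For a finite family $\Sigma$ of multicurves, let $G_\Sigma\le G$ be the subgroup fixing every curve of every member. The set of $x\in G$ that are within $r$ of all $P(v)$, $v\in\Sigma$, is a finite union of cosets $G_\Sigma y$. Consequently:

> **(S)** If $F$ respects a bijection $v\mapsto v'$ and $\bar F$ respects its inverse, then $F(G_\Sigma)$ is at finite Hausdorff distance from $G_{\Sigma'}$ for every finite $\Sigma$.

In particular, $G_\Sigma$ and $G_{\Sigma'}$ are then coarsely equivalent. Virtual containment between such groups is also preserved, because a subgroup lies in a bounded neighbourhood of another exactly when it is virtually contained in it.

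**Proposition 5.1.** *$F$ respects a bijection $\sigma\mapsto\sigma'$ of $\mathcal D$, and $\bar F$ respects its inverse.*

*Proof.* Each piece of $\sigma\in\mathcal D$ supports a rank-two free subgroup $A_i<G$. For $G=\mathcal H$, use twists about two crossing meridians. The $A_i$ commute and have trivial centres, so they generate their direct product $A$. Theorem C applied to $F|_A$ gives a decomposition $\sigma'$.

This does not depend on the choice of the $A_i$. To replace $A_1$ by $A_1^*$, apply Theorem C to the subgroup $\langle A_1,A_1^*\rangle\times A_2\times\dots\times A_k$ and use uniqueness. Then treat the other factors in turn.

Suppose that $d(x,P(\sigma))\le r$. Fix such a product $B$ for each of the finitely many possibilities for $x^{-1}\sigma$. The map $b\mapsto F(xb)$ on $B$ satisfies Theorem C with uniform constants. Its decomposition is $\sigma'$, since $xB$ is at finite Hausdorff distance from $xBx^{-1}$. Taking $b=1$ shows that $F$ respects $\sigma\mapsto\sigma'$.

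Next we show that $\sigma'\in\mathcal D$. Suppose first that $G=\mathcal H$. Then $G_\sigma$ contains $\mathbb Z^{3g-3}$ and coarsely embeds in $G_{\sigma'}$. So $\operatorname{asdim}G_{\sigma'}\ge3g-3$.

A finite-index subgroup of $G_{\sigma'}$ maps to the product of the mapping class groups of the pieces, viewed as punctured surfaces. The kernel consists of multitwists on $\sigma'$. The groups of $S_{1,1}$ and $S_{0,4}$ are virtually free, and that of $S_{1,2}$ is virtually free-by-free. Asymptotic dimension is subadditive in extensions of countable groups [DS]. Hence the product has dimension at most $3g-3-|\sigma'|$, and the kernel has rank $|\sigma'|$.

So a nonzero power of the twist about each curve of $\sigma'$ lies in $\mathcal H$. Every such curve is a meridian [Mc].

Now let $G$ be any of our groups, and suppose that $\sigma'$ has a torus piece $U$. By Theorem C, $G_{\sigma'}$ has unbounded orbits in $\mathcal C(U)$. But if $G=\mathcal H$, it fixes the unique meridian inside $U$. If $G\le\mathcal I$, it acts trivially on $\mathcal C(U)$. Hence there is no torus piece, and $\sigma'\in\mathcal D$.

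Finally, $\bar FF$ and $F\bar F$ are at bounded distance from the identity. By uniqueness in Theorem C, the same construction for $\bar F$ gives the inverse map. ∎

We will need a supply of decompositions.

**Lemma 5.2.**

*(a) A multicurve of meridians, at most two of which are separating, extends to a pants decomposition by adding nonseparating meridians. The same holds with curves in place of meridians.*

*(b) Let $\Pi$ be a pants decomposition by nonseparating curves, and let $c\in\Pi$. Among the decompositions $\sigma\subset\Pi$ without torus pieces, one omits $c$ and one contains $c$.*

*Proof.* (a) Cut $V$ along the disks. If a component has positive genus, add one of its nonseparating meridians. If a component is a ball with at least four spots, then its vertex in the dual graph lies on a cycle, because the graph has at most two bridges. Add a disk that separates the two spots used by this cycle and has at least two spots on each side. This disk is nonseparating in $V$. Repeat until the multicurve is a pants decomposition. The statement for curves follows, since every multicurve consists of meridians of some handlebody.

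(b) The dual graph is cubic and bridgeless, with at least four vertices. Every edge of a bridgeless cubic multigraph lies in a perfect matching, by Schönberger's strengthening of Petersen's theorem [LP]. A matching groups the pants into pairs, and the curves between different pairs form a decomposition.

To omit $c$, use a matching containing $c$. To include $c$, use a matching containing an edge that is adjacent but not parallel to $c$. ∎

## 6. The handlebody group

Let $G=\mathcal H$. The disk complex is the flag complex of meridians under disjointness. By [KS], the natural map from $\mathcal H^\pm$ to its automorphism group is an isomorphism.

**Proposition 6.1.** *There is $h\in\mathcal H^\pm$ such that $F$ respects the map $a\mapsto ha$ on nonseparating meridians.*

*Proof.* **Pants decompositions.** Call a pants decomposition by nonseparating meridians a *system*. Given a system $\Pi$, let $\Sigma=\{\sigma\in\mathcal D:\sigma\subset\Pi\}$. Its union is $\Pi$, by Lemma 5.2(b). We claim that the union $\Pi'$ of $\Sigma'$ is a system.

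The group $G_\Sigma$ is virtually $\mathbb Z^{3g-3}$. By (S) and the Tits alternative [Iv], so is $G_{\Sigma'}$.

Suppose that two curves $b,c$ of $\Pi'$ cross. Then $T_c$ commutes with $G_{\Sigma'}$, and no nonzero power of $T_c$ fixes $b$. This gives an abelian subgroup of $\mathrm{Mod}$ of rank $3g-2$, contrary to [BLM]. So $\Pi'$ is a multicurve of nonseparating meridians.

A complementary component other than a pair of pants would have $\chi\le-2$. It would contain two crossing meridians, giving a nonabelian free subgroup of $G_{\Sigma'}$. This proves the claim. By (S), the same construction for $\bar F$ takes $\Pi'$ back to $\Pi$.

**Nonseparating meridians.** The group fixing all curves of the systems $\Pi_1,\dots,\Pi_n$ is virtually the twist group on $\bigcap\Pi_i$. By (S),
$$\Big|\bigcap\Pi_i\Big|=\Big|\bigcap\Pi_i'\Big|.\tag{6}$$

Every nonseparating meridian $a$ is the intersection of finitely many systems. To see this, take a system $\Pi\ni a$. Each $b\in\Pi\setminus\{a\}$ can be changed, keeping the other curves fixed, by twisting about a meridian in the four-holed sphere around $b$.

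Let $a'$ be the single curve in the intersection of the image systems. By (6), $a\in\Pi$ if and only if $a'\in\Pi'$, for every system $\Pi$. Thus $a\mapsto a'$ is a well-defined bijection of the nonseparating meridians. It preserves disjointness in both directions, by Lemma 5.2(a).

If $x$ is near $P(a)$, then $x$ is uniformly near $P(\Pi)$ for some system $\Pi\ni a$. Since $a'$ lies in $\sigma'$ for some $\sigma\subset\Pi$, Proposition 5.1 shows that $F$ respects $a\mapsto a'$. The same holds for $\bar F$, so (S) applies to this bijection.

**Separating meridians.** Let $c$ be a separating meridian. If a side of $c$ has genus one, let $a$ be the meridian inside that side. Otherwise ignore all references to $a$ below.

Complete $c$ to a pants decomposition by a set $\Delta$ of $3g-4$ nonseparating meridians. As above, each $b\in\Delta\setminus\{a\}$ is crossed by a nonseparating meridian $b^*$ disjoint from $c$. Let $B$ be any finite set of nonseparating meridians disjoint from $c$ that contains $\Delta$ and all the $b^*$.

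The complement of $\Delta'$ has exactly one component $W'$ that is not a pair of pants, and $W'$ is a four-holed sphere. A curve disjoint from all of $B'$ is either $a'$ or a nonperipheral curve in $W'$.

There is at most one curve of the second kind. Two such curves would fill $W'$, whereas some boundary curve of $W'$ is crossed by a member of $B'$. The same argument shows that $c$ and $a$ are the only curves disjoint from all of $B$.

There is also at least one curve of the second kind. Otherwise $G_{B'}$ would be virtually $\langle T_{a'}\rangle$, or finite if there is no $a$. This contradicts (S), since $G_B$ contains $\langle T_c,T_a\rangle$.

Call this curve $c'$. It is a meridian, because $W'$ is planar and bounded by meridians. It is separating, since otherwise its preimage would be a nonseparating meridian other than $a$ that is disjoint from $B$.

Any two choices of $B$ lie in a common one. So $c'$ is independent of the choices, and it is disjoint from $b'$ for every nonseparating meridian $b$ disjoint from $c$. The construction for $\bar F$ sends $c'$ to a separating curve disjoint from $B$, which must be $c$. We have therefore extended our map to a bijection of all meridians.

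It remains to check disjointness for two distinct disjoint separating meridians $c,e$. Complete them to a pants decomposition by nonseparating meridians. No pair of pants has both $c$ and $e$ in its boundary, since its third boundary curve would be separating. So the four-holed spheres $W$ and $W_e$ around $c$ and $e$ are disjoint.

Let $\Delta$ consist of the added curves and a nonseparating meridian in $W_e$. Choose crossing nonseparating meridians $b_1,b_2$ in $W$. Then $b_1',b_2'$ fill the four-holed sphere $W'$ that contains $c'$. Both are disjoint from $e'$, so $c'$ is disjoint from $e'$.

Thus we have an automorphism of the disk complex. By [KS], it is induced by some $h\in\mathcal H^\pm$. ∎

## 7. Subgroups of the Torelli group

In each remaining case we define a graph with vertex set $\mathcal V$ and edges given by disjointness. We also attach a subgroup $Z_v\le G$ to each vertex.

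- For $G=\mathcal I$, the vertices are the separating curves and the bounding pairs. The group $Z_v$ is generated by the corresponding twist or bounding pair map.
- For $G=\mathcal K$, the vertices are the separating curves, with the same groups $Z_v$.
- In case (3), the vertices are the connected subsurfaces $Y$ with $\chi(Y)=-2$ all of whose complementary components have even $\chi\le-4$. The group $Z_Y$ consists of the elements of $G$ supported in $Y$.

In each case, the natural map from $\mathrm{Mod}^\pm$ to the automorphism group of the graph is an isomorphism. For the first two graphs this is due to Brendle and Margalit [BM1]; see [Ki, Theorems 1.1 and 1.2].

For the third graph we use the main theorem on complexes of regions in [BM2]. For a graph with no annular vertices, it gives the conclusion under three hypotheses:

- the graph is connected;
- every complementary component of a vertex contains a vertex;
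- some vertex lies in a subsurface of genus $\hat g$ with connected boundary, where $g\ge3\hat g+1$.

Two-holed tori with connected complement are vertices with $\hat g=2$, and every complementary component of a vertex contains one. They form a single $\mathrm{Mod}$-orbit. Let $Y_0$ be the neighbourhood of the first three curves of the Humphries chain. Every Humphries generator $t$ keeps $Y_0$ inside the genus-two neighbourhood of the first four curves. So $Y_0$ and $tY_0$ have a common neighbour, and the graph is connected.

Say that a finite family $\Sigma\subset\mathcal D$ *defines* $v$ if $G_\Sigma$ is commensurable with $Z_v$.

**Lemma 7.1.** *Every vertex has a defining family, and a family defines at most one vertex. If $\Sigma$ defines a vertex, then so does $\Sigma'$. Distinct vertices $v,w$ are disjoint if and only if $Z_w$ virtually fixes the curves of $v$ (of $\partial v$, in case (3)).*

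*Proof.* Elements of $\mathcal I$ are pure [Iv]. An element of $\mathcal I$ that preserves a torus is trivial on it up to boundary twists, since it acts trivially on its homology.

*Case (2).* Uniqueness and the criterion for disjointness are standard properties of twists.

Let $X$ be a side of $v$ that is not a torus. We claim that some $\sigma\in\mathcal D$ is disjoint from $v$ and has a nonperipheral curve in $X$. For a bounding pair this follows from Lemma 5.2. For a separating curve, complete $v$ to a pants decomposition by nonseparating curves, and replace $v$ by a nonseparating curve $e$. Then use Lemma 5.2(b) to omit $e$. The result is disjoint from $v$, and it has a curve in $X$ because $\chi(X)\le-3$.

For each such side $X$, take $\sigma$ together with its image under a high power of a pseudo-Anosov map of $X$. The resulting family fills every side that is not a torus. So it defines $v$.

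Conversely, suppose that $G_\Sigma$ is virtually $\mathbb Z$, and take $1\ne u\in G_\Sigma$. If $u$ had a pseudo-Anosov component $X$, then no curve of $\Sigma$ would cut $X$. By normality of $G$, every conjugate of $u$ by a mapping class supported in $X$ would lie in $G_\Sigma$. This is impossible in a virtually cyclic group.

So $u$ is a multitwist, and its curves are disjoint from those of $\Sigma$. The support of a nontrivial multitwist in $\mathcal I$ contains a separating curve or a bounding pair [Va]. The support of a multitwist in $\mathcal K$ consists of separating curves [BBM, Appendix]. Hence $G_\Sigma$ contains some $Z_v$.

Thus $\Sigma$ defines a vertex exactly when $G_\Sigma$ is virtually $\mathbb Z$. By (S), this property passes to $\Sigma'$.

*Case (3).* Each complementary component of $Y\in\mathcal V$ can be cut into at least two pieces with $\chi=-2$. Applying pseudo-Anosov maps of these components gives a finite family in $\mathcal D$ that fills each of them, and whose members all have $Y$ as a piece. This family defines $Y$.

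A nonabelian subgroup of $\mathcal I$ contains an element with a pseudo-Anosov component [Iv]. The group $Z_Y$ is nonabelian and is normalized by all mapping classes supported in $Y$. It follows that the curves with finite $Z_Y$-orbit are exactly those that do not cut $Y$. This gives the criterion for disjointness. It also shows that $Z_Y$ is virtually contained in $Z_{Y^*}$ only if $Y=Y^*$.

Now suppose that $\Sigma$ is nonempty and $G_\Sigma$ is nonamenable. Some element has a pseudo-Anosov component $X$, which cannot be a torus. So $X$ lies in a piece of every member of $\Sigma$, and $\chi(X)=-2$. This piece $Y$ is determined by $X$: add the annulus between two isotopic boundary curves of $X$, if there is one.

If $Y\notin\mathcal V$, then some complementary component of $Y$ has $\chi=-2$. That component is also a piece of every member of $\Sigma$. Since $g>3$, it is a two-holed torus with connected complement, so it belongs to $\mathcal V$. In either case, $G_\Sigma$ contains $Z_v$ for some vertex $v$.

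Therefore $\Sigma$ defines a vertex exactly when $G_\Sigma$ is minimal, under virtual containment, among the nonamenable groups of this form. Amenability is invariant under coarse equivalence. So by (S) this property passes to $\Sigma'$. ∎

**Proposition 7.2.** *There is $h\in\mathrm{Mod}^\pm$ such that $F$ respects the map $v\mapsto hv$ on $\mathcal V$.*

*Proof.* If $\Sigma$ defines $v$, let $v'$ be the vertex defined by $\Sigma'$. By (S), $F(Z_v)$ is at finite Hausdorff distance from $Z_{v'}$. So $v\mapsto v'$ is a well-defined bijection.

Suppose that $d(x,P(v))\le r$. Fix a defining family for each of the finitely many possibilities for $x^{-1}v$. Translating by $x$ gives a family $\Sigma$ that defines $v$, with $x$ uniformly near $P(\sigma)$ for all $\sigma\in\Sigma$.

By Proposition 5.1, $F(x)^{-1}\Sigma'$ is one of finitely many families. Hence $F(x)^{-1}v'$ is one of finitely many vertices. So $F$ respects $v\mapsto v'$, and likewise $\bar F$ respects the inverse.

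By (S) and the criterion in Lemma 7.1, this bijection is a graph automorphism. It is therefore induced by some $h\in\mathrm{Mod}^\pm$. ∎

## 8. Proofs of Theorem A and Corollary B

*Proof of Theorem A.* By Propositions 6.1 and 7.2, there is $h\in N$ such that $F$ respects $v\mapsto hv$. Here $v$ ranges over the nonseparating meridians or over $\mathcal V$. Choose finitely many such objects $v_1,\dots,v_n$ whose curves fill $S$.

Every $x\in G$ is uniformly near each $P(xv_i)$. So $F(x)$ is uniformly near each $P(hxv_i)$, and $(hx)^{-1}F(x)$ is uniformly near each $P(v_i)$. Since the $v_i$ fill, this confines $(hx)^{-1}F(x)$ to a finite set that depends only on $G$ and the control of $F$.

This is the required uniform bound. The maps $x\mapsto hx$ and $x\mapsto hxh^{-1}$ are at bounded distance, so existence follows.

If $h_1$ and $h_2$ both work, then $u=h_1^{-1}h_2$ has finitely many conjugates under $G$. So $u$ centralizes a finite-index subgroup of $G$. It therefore fixes every meridian, or every vertex of $\mathcal V$. These actions of $N$ are faithful, so $u=1$. ∎

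*Proof of Corollary B.* The group $N$ acts on $G$ by conjugation, so the statements about quasi-isometry groups follow from Theorem A.

Let $q\colon\Lambda\to G$ be a coarse equivalence. The maps $F_\lambda(x)=q(\lambda\,\bar q(x))$, for $\lambda\in\Lambda$, are coarse equivalences of $G$ with a common control. Theorem A gives elements $h_\lambda\in N$ with $d(F_\lambda(x),h_\lambda x)\le C$ for all $\lambda$ and $x$. By uniqueness, $\lambda\mapsto h_\lambda$ is a homomorphism.

Taking $x=1$ shows that this homomorphism is at bounded distance from $q$. So its kernel is finite, and its image is at finite Hausdorff distance from $G$. The image is therefore commensurable with $G$. ∎
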